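\documentclass[11pt]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,url}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Direct summands via complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the direct summand theorem in mixed characteristic using only textbook commutative algebra. This includes the cases that Bhatt deduced from Faltings' almost purity theorem. The main step is an explicit construction that makes a nilpotent element of a complete intersection divisible by any given power of $p$ in a finite extension which is again a complete intersection.
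\end{abstract}
\maketitle

Hochster's direct summand conjecture, now a theorem, says that a regular ring $R$ splits off, as an $R$-module, from each of its module-finite extensions. Hochster proved it for rings containing a field \cite{Hoc73}, and Heitmann in dimension three \cite{Hei02}. Bhatt \cite{Bha14} used almost purity to treat extensions with restricted ramification. Andr\'e \cite{And18} settled the general case with perfectoid spaces, and shorter proofs followed \cite{Bha18,Ma,Tan}; see \cite{Dos23} for an exposition. The simplest proof known to us is Ma's \cite{Ma}. It avoids almost purity, but it takes as input Andr\'e's flatness lemma for perfectoid rings, whose known proofs use perfectoid spaces \cite{And18,Bha18}, tilting \cite{GR,CS24}, or prisms \cite{BS22}.

The aim of this note is a proof that needs none of this machinery: there are no perfectoid rings in it, no almost mathematics, and no appeal to the flatness lemma. We obtain the main theorem of \cite{Bha14} in the following form.

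\begin{theorem}
\label{main}
Let $R$ be a regular domain whose fraction field has characteristic $0$, and let $R \subset S$ be a module-finite ring extension. Then $R \to S$ splits as a map of $R$-modules. In particular, this holds if $R$ is a domain smooth over a complete $p$-adic discrete valuation ring $V$, and $S$ is the normalisation of $R$ in a finite extension of its fraction field.
\end{theorem}

The second assertion is stated in \cite{Bha14} under two further hypotheses: the residue field $\kappa$ of $V$ satisfies $[\kappa:\kappa^p]<\infty$, and $R \to S$ is unramified away from $pT_1\cdots T_d$ for some \'etale chart $V[T_1,\dots,T_d] \to R$. We use neither.

Theorem \ref{main} is contained in Andr\'e's theorem, so only the proof is new, and its outline is borrowed. We view $S$ as a component of a complete intersection, and single out that component with a high root of an element vanishing on the others. This is the strategy of \cite{Ma}, which builds on \cite{And20}; Gabber found an argument of the same kind \cite{Gab18}. Our contribution is Lemma \ref{key}, a short Noetherian construction which does the work of the perfectoid input.

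In \S\ref{sec:covers}, we prove this lemma and apply it to nilpotent elements. Theorem \ref{main} is deduced in \S\ref{sec:proof}.

\section{Complete intersection covers}
\label{sec:covers}

Throughout this section, $(R,\fm)$ is a complete regular local ring of dimension $d$ and characteristic $0$, whose residue field $k$ is algebraically closed of characteristic $p>0$.

\subsection{Covers}

A local ring $B$ is a \emph{complete intersection} if $B \simeq Q/(f_1,\dots,f_c)$ with $Q$ regular local and $c = \dim Q - \dim B$. Such a ring is Cohen--Macaulay, and the kernel of \emph{any} surjection from a regular local ring $Q$ onto $B$ is generated by $\dim Q - \dim B$ elements \cite[Theorems 17.4 and 21.2]{Mat}.

\begin{definition}
A \emph{cover} is a module-finite local $R$-algebra which is a complete intersection of dimension $d$.
\end{definition}

A cover $B$ is complete and has residue field $k$. It has depth $d$, so it is a free $R$-module by the Auslander--Buchsbaum formula \cite[Theorem 19.1]{Mat}. In particular, $p$ is a nonzerodivisor on $B$.

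\begin{example}
\label{monic}
Let $D$ be obtained from $R$ by formally adjoining roots of $n$ monic polynomials, one after another. Then $D$ is finite free over $R$, and is a product of local rings because $R$ is complete. Each local factor has dimension $d$. It is also the quotient by $n$ elements of a localisation of $R[Y_1,\dots,Y_n]$ at a maximal ideal lying over $\fm$, which is regular of dimension $d+n$. So each local factor of $D$ is a cover.
\end{example}

\subsection{Dividing by $p$}

The following lemma is the heart of the proof.

\begin{lemma}
\label{key}
Let $B$ be a cover, and let $\pi \in B$ satisfy $\pi^p = p$. There is an inclusion of covers $B \subset B'$ such that every $h \in B$ with $h^p \in pB$ lies in $\pi B'$.
\end{lemma}

\begin{proof}
Let $W$ be the Cohen ring of $k$, that is, the complete discrete valuation ring with uniformiser $p$ and residue field $k$. Set $\calO = W[\pi] = W[T]/(T^p-p)$. By Cohen's structure theorem \cite[\S 29]{Mat}, there is a surjection $Q = \calO[[Y_1,\dots,Y_r]] \to B$ taking $\pi$ to $\pi$. Its kernel is an ideal $(f_1,\dots,f_c)$ with $\dim Q = d+c$. The ring
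\[ Q' = \calO[\pi^{1/p}][[Y_1^{1/p},\dots,Y_r^{1/p}]] \]
is regular local and finite free over $Q$. We have
\[ Q'/\pi Q' = k[[\pi^{1/p},Y_1^{1/p},\dots,Y_r^{1/p}]]/(\pi), \qquad Q/pQ = k[[\pi,Y_1,\dots,Y_r]]/(\pi^p). \]
As $k$ is perfect, the $p$-th power map $Q'/\pi Q' \to Q'/pQ'$ is therefore an isomorphism onto the subring $Q/pQ$. Denote it by
\[ \phi \colon Q'/\pi Q' \xrightarrow{\ \sim\ } Q/pQ. \]
Since $\phi$ is surjective, we can write $f_i = F_i^p + pG_i$ with $F_i, G_i \in Q'$. Define
\begin{equation}
\label{eq:construction}
B' = Q'[Z_1,\dots,Z_c]\big/\big(F_i - \pi Z_i,\ \ Z_i^p + G_i \ :\ 1 \leq i \leq c\big).
\end{equation}
In $B'$ we have $f_i = (\pi Z_i)^p + pG_i = p(Z_i^p+G_i) = 0$, so $Q \to B'$ factors through $B$. The equations $Z_i^p+G_i$ are monic, so $B'$ is finite over $Q'$, and hence over $B$. Three things remain to be checked.

\emph{The map $B \to B'$ is injective.} After inverting $p$, the first equations in \eqref{eq:construction} say $Z_i = F_i/\pi$, and the second ones become $f_i/p = 0$. Thus $B'[1/p] = B[1/p] \otimes_Q Q'$, which is free of positive rank over $B[1/p]$. Injectivity follows, as $B \subset B[1/p]$.

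\emph{The ring $B'$ is a cover.} It is a finite extension of $B$, so it has dimension $d$. It is local, because it is finite over $Q'$ and each $Z_i^p+G_i$ has exactly one root in the residue field $k$ of $Q'$. So $B'$ is the quotient by $2c$ elements of a localisation of $Q'[Z_1,\dots,Z_c]$ at a maximal ideal lying over that of $Q'$. This localisation is regular of dimension $d+2c$, so $B'$ is a complete intersection.

\emph{The divisibility holds.} Let $h \in B$ satisfy $h^p \in pB$, and lift it to $\tilde h \in Q$. Then $\phi(\tilde h) = \tilde h^p$ lies in the ideal of $Q/pQ$ generated by the elements $f_i = \phi(F_i)$. As $\phi$ is an isomorphism, $\tilde h \in (\pi,F_1,\dots,F_c)Q'$. Since $F_i = \pi Z_i$ in $B'$, we get $h \in \pi B'$.
\end{proof}

Repeating the construction makes nilpotent elements as divisible as we like.

\begin{proposition}
\label{nilp}
Let $B$ be a cover containing an element $\pi$ with $\pi^p=p$. For every nilpotent $h \in B$ and every $N \geq 1$, there is an inclusion of covers $B \subset B'$ with $h \in p^N B'$.
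\end{proposition}

\begin{proof}
Apply Lemma \ref{key} repeatedly, with the same $\pi$, to get covers $B = B_0 \subset B_1 \subset \cdots$. Their union $B_\infty$ is $p$-torsion free. We claim that, for $y \in B_\infty$ and $n \geq 0$,
\[ y^p \in p^n B_\infty \quad \Longrightarrow \quad y \in \pi^n B_\infty. \]
This is trivial for $n=0$. If $n \geq 1$, then $y^p \in pB_j$ for some $j$ with $y \in B_j$, so $y = \pi z$ with $z \in B_{j+1}$. Cancelling $p$ gives $z^p \in p^{n-1}B_\infty$, and the claim follows by induction.

Consequently, the ideal $J = \bigcap_n p^n B_\infty = \bigcap_n \pi^n B_\infty$ contains $y$ whenever it contains $y^p$. Since $h^{p^e} = 0$ for some $e$, it contains $h$. Thus $h \in p^N B_j$ for some $j$, and we take $B' = B_j$.
\end{proof}

\begin{remark}
The ring $B_\infty$ has a familiar meaning, which we do not use. Frobenius induces an isomorphism $B_\infty/\pi \simeq B_\infty/p$, so the $p$-adic completion of $B_\infty$ is perfectoid. Lemma \ref{key} is thus a finite-level relative of Andr\'e's flatness lemma, especially of the versions in \cite[16.9.17]{GR} and \cite[\S 2.3]{CS24}. Adjoining the fractions $F_i/\pi$ is a step towards the root closure studied by Roberts \cite{Rob08}, and $f_i = F_i^p+pG_i$ is a form of the identity defining a $\delta$-ring, as used in \cite{BS22}. The point of \eqref{eq:construction} is that a single such step already gives a finite complete intersection, whose flatness over $R$ is automatic.
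\end{remark}

\section{Proof of Theorem \ref{main}}
\label{sec:proof}

We first recall Hochster's criterion for splitting \cite{Hoc73}, with its short proof.

\begin{lemma}
\label{criterion}
Let $(R,\fm)$ be a complete regular local ring, and let $R \subset S$ be a module-finite extension. If $IS \cap R = I$ for every $\fm$-primary ideal $I$, then $R \to S$ splits.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_d$ be a regular system of parameters. Then $E = H^d_\fm(R) = \colim_t R/(x_1^t,\dots,x_d^t)$ is the injective hull of the residue field, and $\Hom_R(E,E) = R$ by Matlis duality. By hypothesis, $E \to S \otimes_R E$ is a filtered colimit of injections, so it is injective. Applying $\Hom_R(-,E)$ shows that evaluation at $1$ is a surjection $\Hom_R(S,R) \to R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The second assertion is a special case of the first: a smooth $V$-algebra is regular and flat over $V$, and the normalisation of a normal Noetherian domain in a finite separable extension is module-finite. We prove the first.

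\emph{Standard reductions.} Splitting means that $\Hom_R(S,R) \to R$ is surjective. This can be tested locally and after faithfully flat base change, so we may assume that $(R,\fm)$ is local. By \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA} and completion, there is a flat local map from $R$ to a complete Noetherian local ring which has algebraically closed residue field and whose maximal ideal is generated by $\fm$. That ring is again regular of characteristic $0$, and we replace $R$ by it. We may also replace $S$ by its quotient by a prime lying over $(0)$. Then $S$ is a subring of an algebraic closure $\Omega$ of the fraction field of $R$. If the residue characteristic is $0$, the trace divided by the degree is a splitting. So we may assume that $R$ is as in \S\ref{sec:covers}.

Extend the $\fm$-adic order valuation of $R$ to a valuation $v \colon \Omega \to \Q \cup \{\infty\}$. Then $v \geq 1$ on $\fm$, and $v \geq 0$ on elements integral over $R$. Suppose that $R \to S$ does not split. By Lemma \ref{criterion}, there are an $\fm$-primary ideal $I$ and an element $u \in R \smallsetminus I$ with
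\[ u = y_1s_1 + \dots + y_ns_n, \qquad y_j \in I, \quad s_j \in S. \]

\emph{Lifting the relation to a cover, up to a nilpotent.} Choose monic polynomials $P_j$ over $R$ with $P_j(s_j)=0$, and set
\[ C = R[\pi,Y_1,\dots,Y_n]/(\pi^p-p,\ P_1(Y_1),\dots,P_n(Y_n)). \]
Let $\alpha \colon C \to \Omega$ be an $R$-algebra map sending $Y_j$ to $s_j$ and $\pi$ to a $p$-th root of $p$. Its kernel $\fp$ contains
\[ a = u - (y_1Y_1 + \dots + y_nY_n). \]
As $C$ is finite over $R$ and $\fp \cap R = 0$, the prime $\fp$ is minimal. So $a$ is nilpotent in $C_\fp$, that is, $ga^e = 0$ for some $g \in C \smallsetminus \fp$ and $e \geq 1$. Since $\alpha(g) \neq 0$, we can choose an integer $q > v(\alpha(g)) \geq 0$.

Extend $\alpha$ to $C[\gamma]/(\gamma^q-g)$ by choosing a $q$-th root of $\alpha(g)$, and let $B$ be the local factor of this ring through which $\alpha$ factors. By Example \ref{monic}, $B$ is a cover. In $B$ we have $\gamma^q a^e = 0$, so
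\begin{equation}
\label{eq:small}
\gamma a \text{ is nilpotent}, \qquad \text{and} \qquad v(\alpha(\gamma)) = v(\alpha(g))/q < 1.
\end{equation}

\emph{The contradiction.} Choose $N$ with $p^N \in I$. Proposition \ref{nilp} gives an inclusion of covers $B \subset B'$ with $\gamma a \in p^NB' \subset IB'$. As $u - a \in IB'$, we get $\gamma u \in IB'$. Expand $\gamma$ in an $R$-basis of the free module $B'$. Each coefficient multiplies $u$ into $I$, so none of them is a unit. Therefore $\gamma \in \fm B'$.

Since $B \subset B'$ is a finite extension and $\Omega$ is algebraically closed, $\alpha$ extends to $B'$ by lying over. The elements of $\alpha(B')$ are integral over $R$, so $\gamma \in \fm B'$ forces $v(\alpha(\gamma)) \geq 1$. This contradicts \eqref{eq:small}.
\end{proof}

\begin{remark}
Testing membership in an ideal with multipliers of small valuation goes back to Hochster and Huneke \cite{HH91}, and is central to \cite{Hei02}. Here it suffices to find one multiplier of valuation less than $1$, in one finite free $R$-algebra. Together with Hochster's theorem in characteristic $p$ \cite{Hoc73}, Theorem \ref{main} gives the direct summand theorem for all regular rings.
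\end{remark}

\end{document}
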